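\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\rcat}{rcat}
\DeclareMathOperator{\cupl}{cup}
\DeclareMathOperator{\Mwgt}{Mwgt}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Spin}{\mathbf{Spin}}
\newcommand{\SO}{\mathbf{SO}}
\newcommand{\SU}{\mathbf{SU}}
\newcommand{\Symp}{\mathbf{Sp}}
\newcommand{\Un}{\mathbf{U}}
\newcommand{\F}{\mathbb F_2}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\m}{\mathfrak m}
\title[L-S category of $\Spin(10)$ and of groups of higher rank]{Lusternik-Schnirelmann category of $\Spin(10)$ and of classical groups of higher rank}
\author{Claude}
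\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $G$ be a compact simply-connected Lie group. We bound $\cat(G)$ in terms of the stable category of $G$, and estimate the latter for spinor groups by a filtered transfer along the subgroup $\SU(5)$. This gives $\cat(\Spin(10))=9$ and $9\le\cat(\Spin(11))\le10$. We also prove $\cat(\Symp(n))=o(n^2)$. Thus the formula conjectured by Hunziker and Sepanski fails both for spinor groups and for symplectic groups. In the opposite direction, the Morava $E$-theory Euler class of the covering $\Spin(n)\to\SO(n)$ yields $\cat(\SO(n))\ge n\log_2n-O(n\log\log n)$. This is asymptotically twice the mod $2$ cup-length, so the expected equality of the two invariants fails for all large $n$.
\end{abstract}
\maketitle

\section*{Introduction}

We write $\cat(X)$ for the normalized Lusternik-Schnirelmann category, or L-S category. Thus $\cat(X)\le m$ means that $X$ is a union of $m+1$ open sets with null-homotopic inclusions. Let $e_m:P^m(\Omega X)\to X$ be the canonical map from the $m$-th projective space of $\Omega X$. As a fibration, it is the $(m+1)$-fold fibrewise join of the path fibration, and it has a section exactly when $\cat(X)\le m$ (see Ganea \cite{Ga}).

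The module weight $\Mwgt(X;\F)$ used by Iwase-Kono \cite{IK} is the least $m$ for which $e_m^*$ has a left inverse compatible with mod $2$ cohomology operations. It lies between the cup-length $\cupl(X;\F)$ and $\cat(X)$. Our upper bounds pass through Rudyak's stable category \cite{Ru1}, which for Lie groups takes the following form (see Section \ref{s:stable}).

\begin{defn}
Let $G$ be a compact connected Lie group of dimension $d$. The degree of a class in $\pi_d^s(P^m(\Omega G))$ is its image in $H_d(G;\Z)=\Z$. We denote by $\rcat(G)$ the least $m$ for which there is a class of degree one.
\end{defn}

The degrees form a subgroup of $\Z$, so an inequality $\rcat(G)\le m$ can be checked one prime at a time.

Singhof \cite{Si} proved $\cat(\SU(n))=n-1$. In the other classical families only the first few values are known. Iwase-Mimura-Nishimoto \cite{IMN1} treated $\Spin(7)$ and $\Spin(8)$, and Iwase-Kono \cite{IK} proved $\cat(\Spin(9))=8$. From such data, Hunziker-Sepanski \cite{HS} conjectured
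\begin{equation}\label{eq:HS}
\cat(\Spin(2n+1))=\cat(\Symp(n))=\lfloor (n+2)^2/4\rfloor-1 .
\end{equation}
The best upper bound for symplectic groups known to us is $\cat(\Symp(n))\le\binom{n+1}2$, due to Mac\'ias-Virg\'os and Pereira-S\'aez \cite{MP}. For rotation groups, the equality
\begin{equation}\label{eq:cup}
\cat(\SO(n))=\cupl(\SO(n);\F)
\end{equation}
holds for $n\le9$ (see \cite{IMN2}). Iwase-Kikuchi-Miyauchi \cite{IKM} proved it for $n=10$ and suggested it for all $n$. In this paper we determine the category of the next spinor group, and we disprove both (\ref{eq:HS}) and (\ref{eq:cup}).

\section{Main results}

Our first result converts stable information into an upper bound.

\begin{thm}\label{t:stable}
Let $G$ be a compact simply-connected Lie group of dimension $d$ with $\rcat(G)\le m$. If $r\ge1$ and $d\le2^r(3m+1)+1$, then $\cat(G)+1\le r(m+1)$.
\end{thm}

The case $r=1$ is a stable range theorem of the kind due to Rudyak \cite{Ru2}. The point of the general case is that only a logarithmic factor is lost outside the stable range. For spinor groups we obtain the following.

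\begin{thm}\label{t:10}
$\cat(\Spin(10))=\Mwgt(\Spin(10);\F)=9$.
\end{thm}

\begin{thm}\label{t:11}
$9\le\cat(\Spin(11))\le10$.
\end{thm}

The new content of these two theorems is in the upper bounds. The lower bound in Theorem \ref{t:10} adapts the $Sq^4$ argument of \cite{IK}; see also Choi \cite{Ch} for category weights of spinor groups. Formula (\ref{eq:HS}) predicts $11$ for $\Spin(11)$, so it fails for the first spinor group not covered by \cite{IK}. For symplectic groups, even its order of growth is wrong.

\begin{thm}\label{t:sp}
$\cat(\Symp(n))/n^2\to0$ as $n\to\infty$.
\end{thm}

Let $v(j)$ be the exponent of $2$ in $j$. The cohomology ring of $\SO(n)$ gives
\[
\cupl(\SO(n);\F)=\sum_{j=1}^{n-1}2^{v(j)}=\tfrac12n\log_2n+O(n).
\]

\begin{thm}\label{t:so}
$\cat(\SO(n))\ge n\log_2n-O(n\log\log n)$. In particular, {\rm(\ref{eq:cup})} fails for all sufficiently large $n$. An explicit counterexample is $n=278530$.
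\end{thm}

\begin{rem}
We do not decide between the two values in Theorem \ref{t:11}. The least counterexample to {\rm(\ref{eq:cup})} and the exact orders of growth in the three families also remain open.
\end{rem}

From now on, $P^m$ stands for $P^m(\Omega G)$.

\section{Proof of Theorem \ref{t:stable}}\label{s:stable}

All constructions in this section are fibrewise over $G$. For a fibration $Z\to G$, let $S[Z]$ be its unreduced suspension spectrum, with augmentation $\epsilon:S[Z]\to S[G]$. A \emph{stable section} of $Z$ is a right homotopy inverse of $\epsilon$. Equivalently, it is a section of the homotopy fibre $Z^{st}$ of $\Omega^\infty\epsilon$ over the unit.

Since $G$ is parallelizable, Atiyah duality identifies the spectrum of sections of $S[Z]$ with $\Sigma^{-d}\Sigma^\infty Z_+$, naturally in $Z$ (see \cite{MS}). Put $F=P^m$. A class of degree one therefore gives a map $S[G]\to S[F]$ whose composite with $\epsilon$ has degree $\pm1$ on the fibres. This composite is an equivalence, so $F$ has a stable section $\sigma$. In particular $e_m$ has a stable right inverse, which is Rudyak's condition. Conversely, such an inverse lifts the framed fundamental class.

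We need two observations.

(a) \emph{The map $S[Z]\to S[Z*F]$ induced by the inclusion factors through $\epsilon$, compatibly with augmentations.} Indeed, the two maps $Z\times_GF\to Z*F$ through $Z$ and through $F$ are homotopic. Composing this homotopy with $1\wedge\sigma:S[Z]\to S[Z\times_GF]$ gives the assertion.

(b) \emph{Let $Y$ have $c$-connected fibres, $c\ge1$, and let $\sigma'$ be a stable section of $Y$. Then the homotopy fibre $Y'$ of $Y\to Y^{st}$ over $\sigma'$ has $2c$-connected fibres.} This is the Freudenthal suspension theorem.

Suppose given a map $Z*F\to Y$. By (a), the composite $Z\to Y\to Y^{st}$ is homotopic to the constant map at a section $\sigma'$. Hence $Z\to Y$ lifts to $Y'$.

Now start with the identity map of $Y_0=F^{*r}$. Its fibres are $(3m+1)$-connected, because $G$ is $2$-connected. By induction we obtain maps
\[
F^{*(r-j)}\longrightarrow Y_j\longrightarrow Y_0\qquad(0\le j\le r-1),
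\]
where $Y_j$ has $2^j(3m+1)$-connected fibres. The map $F\to Y_{r-1}$ gives $Y_{r-1}$ a stable section. One more application of (b) gives $Y_r\to Y_0$, where the fibres of $Y_r$ are $2^r(3m+1)$-connected and hence $(d-1)$-connected. Thus $Y_r$ has a section, and so does $Y_0=P^{r(m+1)-1}$. This proves Theorem \ref{t:stable}.

\section{Bar spectral sequence}\label{s:bar}

Let $G$ be simply-connected. By Bott \cite{Bo}, $\Omega G$ has only even cells. The spectrum $X_m=\Sigma^\infty(G/P^m)$ is filtered with quotients $\Sigma^k(\Omega G)^{\wedge k}$, $k>m$, so its cells have dimension at least $3m+3$. If the framed fundamental class has zero image $o_m\in\pi_d(X_m)$, then $\rcat(G)\le m$. We abbreviate $\Ext_{BP_*BP}(BP_*,-)$ to $\Ext(-)$.

\begin{lem}\label{l:filt}
If $H_*(\Omega G;\Z_{(p)})$ is a polynomial algebra on $r$ generators and $m\ge r$, then $o_m$ has Adams-Novikov filtration at least $m-r$ at $p$.
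\end{lem}

\begin{proof}
The bar complex of this algebra is exact in homological degrees above $r$. So for $k\ge r$, the module $H_*(X_k;\Z_{(p)})$ is isomorphic to the image of the differential on the $(k+1)$-st term. It is free and lies in degrees congruent to $k+1$ modulo $2$. Hence $BP\wedge X_k$ is a wedge of suspensions of $BP$ of that parity, and $X_k\to X_{k+1}$ is null after smashing with $BP$.
\end{proof}

In Sections \ref{s:bar}--\ref{s:11} we put $H=\SU(5)$, $B=G/H$ and $b=\dim B$, and consider the two cases
\begin{equation}\label{eq:cases}
(G,d,b,m)=(\Spin(10),45,21,9)\quad\text{or}\quad(\Spin(11),55,31,10).
\end{equation}

\begin{prop}\label{p:odd}
In both cases, $o_m$ vanishes at every odd prime $p$.
\end{prop}

\begin{proof}
Since $G$ has no odd torsion, Lemma \ref{l:filt} applies with $r=5$. Thus $o_m$ has filtration at least $4$, respectively $5$. It lies $15$, respectively $22$, dimensions above $3m+3$. Put $q=2p-2$. By the edge theorem \cite[Chapter 5]{Ra}, $\Ext^{2a,t}(BP_*)=0$ for $t<apq$ and $\Ext^{2a+1,t}(BP_*)=0$ for $t<(ap+1)q$. So filtration at least $4$ requires stem at least $20$, and filtration at least $5$ requires stem at least $23$. As $BP_*(X_m)$ is free, the result follows.
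\end{proof}

From here to the end of Section \ref{s:11}, we localize at $2$. By \cite{Bo}, we have
\begin{equation}\label{eq:bott}
\begin{aligned}
H_*(\Omega\Spin(10);\F)&=\F[u_2,u_4,u_6,u_8,u_{10},u_{14}]/(u_2^2),\\
H_*(\Omega\Spin(11);\F)&=\F[u_2,u_4,u_6,u_8,u_{10},u_{14},u_{18}]/(u_2^2,u_4^2).
\end{aligned}
\end{equation}
The classes $x_3,x_5,x_7,x_9\in H^*(G;\F)$ restrict to generators of $H^*(\SU(5);\F)$. So we may take $u_2,\dots,u_8$ from the generating complex $\C P^4\subset\Omega H$.

Let $C_j=\widetilde{BP}_*(\Omega G)^{\otimes j}$ be the $j$-th term of the bar complex $C$, and put
\[
\mathcal E^{s,t}(j)=\Ext^{s,2j+2t}(C_j).
\]

\begin{lem}\label{l:van}
If $\mathcal E^{s,t}(j)\ne0$, then $t\ge s+\min(s,j)$ and $t\ge s+3\min(s,4,j-4)$.
\end{lem}

\begin{proof}
Let $W=\tilde H^*(\Omega G;\F)$, with degree $2t+2$ renamed $t$ and $Sq^{2i}$ renamed $Sq^i$. This is a module over the Steenrod algebra $\mathcal A$. Filtering $C_j$ by the powers of $(2,v_1,v_2,\dots)$, we see that $\mathcal E^{s,t}(j)=0$ if $\Ext_{\mathcal A}^{s,t'}(W^{\otimes j},\F)=0$ for all $t'\le t$. Let $Z_s$ be the $s$-th syzygy in a minimal free resolution of $W^{\otimes j}$, and let $l_s$ be its bottom degree. Since $l_{s+1}>l_s$, it suffices to show $l_a\ge2a$ for $a\le j$ and $l_a\ge4a$ for $a\le\min(4,j-4)$.

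In degrees $0$ and $1$, $W$ is spanned by $u$ and $Q_0u=u^2$, and $Q_1u=u^4$ is non-zero on $\C P^4$. By the K\"unneth formula and dimension shifting, the $Q_0$-homology of $Z_s$ vanishes below degree $2j+s$, and its $Q_1$-homology vanishes below degree $j+3s$. The bounds now follow by induction from two facts about a module $Z$ which vanishes below degree $l$.

(i) If its $Q_0$-homology vanishes in degree $l$, then its first syzygy vanishes below degree $l+2$.

(ii) If its $Q_0$-homology vanishes through degree $l+3$ and its $Q_1$-homology through degree $l+4$, then its first syzygy vanishes below degree $l+4$.

Fact (i) is clear. Fact (ii) is the Adams-Margolis criterion \cite{AM} in a range, and we give the argument. First, if $|x|\le l+3$ and $Q_0Q_1x=0$, then $x\in Q_0Z+Q_1Z$. Indeed, $Q_0x=Q_1x'$ with $Q_0Q_1x'=0$. By induction on the degree, $x'=Q_0x''$, and then $x+Q_1x''$ is a $Q_0$-cycle.

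Next let $|x|\le l+1$, and suppose that $x$ is killed by the top class $Q_0Q_1Sq^2$ of $\mathcal A(1)$. Then $Sq^2x=Q_0y+Q_1z$ for some $y,z$. Applying $Sq^3$ gives $Q_0Q_1(y+Sq^2z)=0$. Hence $Q_0y=Sq^3z$ and $Sq^2(x+Sq^1z)=0$. Since $Sq^2Sq^2=Q_0Q_1$, we get $x\in Q_0Z$. So the minimal generators of degrees $l$ and $l+1$ generate a free $\mathcal A(1)$-module, which splits off. The complement vanishes below degree $l+2$, and $Q_0$ is injective on it in that degree. As $\mathcal A=\mathcal A(1)$ through degree $3$, this proves (ii).
\end{proof}

\section{Filtered transfer}\label{s:transfer}

We use the category of $BP$-synthetic spectra of Pstr\k{a}gowski \cite{Ps}, localized at $2$. The functor $\nu$ from spectra to this category is symmetric monoidal on spectra with even cells. We index the spheres by
\[
S^{n,w}=\Sigma^w\nu S^{n-w},
\]
and call $n$ the \emph{dimension} and $w$ the \emph{weight}. The canonical element $\tau$ then acts as $\pi_{n,w}\to\pi_{n,w+1}$. We need the following facts from \cite{Ps} and \cite[Section 9]{BHS}.

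\begin{enumerate}
\item Inverting $\tau$ is a symmetric monoidal, colimit-preserving functor to spectra, and $\tau^{-1}\nu X=X$.
\item Modules over $S^{0,0}/\tau$ embed monoidally in the stable category of $BP_*BP$-comodules, with $\nu X/\tau$ corresponding to $BP_*X$. In particular,
\[
\pi_{n,w}(\Sigma^k\nu X/\tau)=\Ext^{k-w,n-w}(BP_*X).
\]
\item $\pi_{n,w}S^{0,0}=0$ if $n<0$ or $w<-n$, and $\pi_{0,*}S^{0,0}=\Z_{(2)}[\tau]$. Also $\pi_{n,w}(\nu BP\otimes\nu X)$ is $BP_nX$ for $w\ge0$ and is zero for $w<0$.
\end{enumerate}

Suppose that $X$ is built from cells $S^{n,w}$ with $n\ge0$, finitely many in each dimension. By (3), $\pi_{n,w}X=0$ for $w\ll0$, and $X$ has a cellular chain complex over the graded local ring $\Z_{(2)}[\tau]$. The usual Hurewicz argument gives $X$ a cell structure indexed by a basis of the homology of $\F\otimes_{BP_*}X/\tau$, and shows that this homology detects equivalences. The complexes of comodules below have finitely many terms in each internal degree, so the groups $\pi_{n,w}(X/\tau)$ can be computed in the ordinary derived category.

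Let $Y_k(G)$ be the group of $(k+1)$-tuples of paths in $G$ which start at the identity and have a common end point. Then $Y_k(G)\simeq(\Omega G)^k$, and the simplicial group $Y_\bullet(G)$ is a model of the bar construction on $\Omega G$. We obtain an associative algebra
\[
A(G)=|\nu\Sigma^\infty_+Y_\bullet(G)|,
\]
and $A(G)/\tau$ is the bar complex $C$ with its shuffle product. The simplicial skeleta $A_k$ of $A(G)$ satisfy $\tau^{-1}A_k=\Sigma^\infty_+P^k$ and $A_k/A_{k-1}=\Sigma^k\nu(\Omega G)^{\wedge k}$.

Put $U=\widetilde{BP}_*(\C P^4)$, so that $BP_*(\Omega H)=\Sym(U)$. The shuffle product gives an equivalence of comodule algebras $\Lambda(U)\to A(H)/\tau$, with $U$ in homological degree one. A generator $\omega$ of $\Lambda^4U$ is primitive, of dimension $24$ and weight $4$.

Let $\mathfrak h$ be the adjoint representation of $H$. The group $Y_k(H)$ acts on $\Sigma^{-24}S^{\mathfrak h}$ through the end point map, and we define
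\[
Q=A(G)\otimes_{A(H)}\nu(\Sigma^{-24}S^{\mathfrak h}).
\]
Since $TB\oplus(G\times_H\mathfrak h)$ is trivial, $\tau^{-1}Q$ is the Thom spectrum of the stable normal bundle of $B$. The Pontryagin-Thom collapse is a class $[B]\in\pi_b(\tau^{-1}Q)$ of degree one.

Let $Y_\bullet$ be the diagonal of the bisimplicial bar construction on $(Y_\bullet(G),Y_\bullet(H),*)$, so that $|Y_\bullet|\simeq B$. Then $Q=|\nu Y^{\mathfrak h}_\bullet|$, where $Y^{\mathfrak h}_\bullet$ is the corresponding simplicial Thom spectrum. The end point map $Y_k(H)\to H$ is null-homotopic, so $BP_*Y^{\mathfrak h}_\bullet=BP_*Y_\bullet$ as simplicial comodules. Thus $Q/\tau=C\otimes^{\mathbb L}_{\Lambda(U)}BP_*$. We represent it by the Koszul complex
\[
K=\bigoplus_{i,j}C_j\otimes\Gamma^iU,
\]
where $\Gamma$ denotes divided powers and $C_j\otimes\Gamma^iU$ has homological degree $j+2i$. Since $U\omega=0$, there is a chain map $\bar\omega:K\to C$ which sends $c\otimes1$ to $c\omega$ and vanishes for $i>0$.

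\begin{lem}\label{l:T}
There is a map $T:S^{24,4}\otimes Q\to A(G)$ such that $\tau^{-1}T$ has odd degree on top homology and $T/\tau$ is a unit multiple of $\bar\omega$.
\end{lem}

\begin{proof}
Since $A(H)/\tau\simeq\Lambda(U)$, the object $A(H)$ is finite, with top cell $S^{24,4}$. Multiplication followed by the collapse onto this cell gives a module map $A(H)\to S^{24,4}\otimes DA(H)$, where $D$ denotes the dual. It is an equivalence by Poincar\'e duality in the exterior algebra. So module maps $M\to A(H)$ correspond to maps $M\to S^{24,4}$, and the same holds modulo $\tau$.

Take $M=S^{24,4}\otimes\nu(\Sigma^{-24}S^{\mathfrak h})$ and the identity of the underlying sphere. We obtain a module map of degree one on the top cell. By the correspondence modulo $\tau$, its reduction is a unit multiple of the inclusion $BP_*\omega\to\Lambda(U)$. Applying $A(G)\otimes_{A(H)}-$ gives $T$. On top homology, $\tau^{-1}T$ induces the isomorphism $H_b(B)\otimes H_{24}(H)\to H_d(G)$.
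\end{proof}

\begin{lem}\label{l:E}
The homology $E=H_*(K)$ is the $BP_*$-algebra
\[
\Gamma(\rho_6)\otimes\Lambda(\varepsilon_{11},\varepsilon_{15}),\quad\text{respectively}\quad
\Gamma(\rho_6,\rho_{10})\otimes\Lambda(\varepsilon_{11},\varepsilon_{15},\varepsilon_{19}).
\]
The subscripts are dimensions, and $\rho_i$ and $\varepsilon_i$ have homological degrees $2$ and $1$. The dual algebra is polynomial on duals of the $\rho_i$ and exterior on duals of the $\varepsilon_i$.
\end{lem}

\begin{proof}
We treat $\Spin(11)$; the other case is the same with one generator and one relation fewer. By (\ref{eq:bott}) and Nakayama's lemma, $BP_*(\Omega G)$ is the quotient of $\Sym(U)[u_{10},u_{14},u_{18}]$ by a regular sequence of two elements, of degrees $4$ and $8$. For reasons of degree they lie in $\Sym(U)$. Tate's resolution \cite{Ta} shows that $C$ is equivalent, as an algebra over $\Lambda(U)$, to
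\[
\Lambda(U)\otimes\Lambda(\varepsilon_{11},\varepsilon_{15},\varepsilon_{19})\otimes\Gamma(\rho_6,\rho_{10}),\qquad d\varepsilon_i=0,\quad d\rho_i\in U.
\]
The differential vanishes modulo $U$, which gives $E$. The diagonal of $Y_\bullet$ makes $E$ a torsion-free Hopf algebra. The reduced coproducts of its generators vanish for reasons of degree, and the last assertion follows.
\end{proof}

We write $E_w$ for the part of homological degree $w$, graded by dimension.

\begin{prop}\label{p:key}
In either case of {\rm(\ref{eq:cases})}, if $[B]$ lifts to $\pi_{b,5}Q$, then $\cat(G)\le m$.
\end{prop}

\begin{proof}
Applying $T$ to the lift gives $x\in\pi_{d,9}A(G)$ of odd degree. Let $\bar x$ be its image in $\pi_{d,9}(A(G)/A_m)$. We show $\bar x=0$.

First we work modulo $\tau$. The terms with $i+j\le m-4$ form a subcomplex $K'\subset K$, which $\bar\omega$ carries into $A_m/\tau$. So the reduction of $\bar x$ comes from $\pi_{b,5}(K/K')$. Put $k=i+j$. The generators of $\Gamma^iU$ have internal degree at least $2i$. Hence $\pi_{b,5}(K/K')$ is built from subquotients of the groups $\mathcal E^{s,t}(j)$ with
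\[
k\ge m-3,\qquad s=k+i-5,\qquad t\le\tfrac12(b-5)-k.
\]
The condition $t\ge s$ leaves only the following possibilities.
\[
\begin{array}{c|c|l|c}
G&k&(j,s)&t\le\\ \hline
\Spin(10)&6&(6,1),(5,2)&2\\
\Spin(11)&7&(7,2),(6,3),(5,4),(4,5),(3,6)&6\\
&8&(8,3),(7,4),(6,5)&5\\
&9&(9,4)&4
\end{array}
\]
All these groups vanish by Lemma \ref{l:van}. Thus $\bar x\in\tau\cdot\pi_{d,8}(A(G)/A_m)$.

For $w\le8$, the group $\pi_{d,w}((A(G)/A_m)/\tau)$ is built from subquotients of $\mathcal E^{s,t}(k)$ with $k>m$, $s=k-w$ and $2t-s=d-3k$. Since $d$ is odd, $w$ must be odd, so $w\le7$. For $\Spin(10)$ we get $s\ge3$ and $2t-s\le15$, while Lemma \ref{l:van} requires $2t-s\ge21$. For $\Spin(11)$ we get $s\ge4$ and $2t-s\le22$, while the lemma requires $2t-s\ge28$. So these groups vanish for all $w\le8$, and therefore $\pi_{d,8}(A(G)/A_m)=0$.

Hence $x$ lifts to $A_m$, and $\pi_d^s(P^m)$ contains a class of odd degree. With Proposition \ref{p:odd}, this gives $\rcat(G)\le m$. Since $d\le6m+3$, Theorem \ref{t:stable} applies with $r=1$.
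\end{proof}

\section{Proof of Theorem \ref{t:10}}\label{s:10}

Let $G=\Spin(10)$. The group $\pi_{21,w}(Q/\tau)$ vanishes for even $w$. For odd $w\ge7$ it is built from $\Ext^{k-w}(E_k)$ with $k\ge7$. These $E_k$ vanish below dimension $24$ by Lemma \ref{l:E}, so the group is again zero. Hence $\tau:\pi_{21,w-1}Q\to\pi_{21,w}Q$ is onto for all $w\ge6$, and $[B]$ lifts to weight $5$. Proposition \ref{p:key} gives $\cat(G)\le9$.

It remains to show $\Mwgt(G;\F)\ge9$. In the rest of this section, cohomology has coefficients in $\F$. Put $X=\SO(10)/\Un(5)$. By \cite{MT,IKT}, we have
\begin{gather*}
H^*(X)=\F[x_2,x_6]/(x_2^8,x_6^2),\qquad Sq\,x_6=x_6+x_2^4,\\
H^*(G)=\F[x_3]/(x_3^4)\otimes\Lambda(x_5,x_7,x_9,z),\qquad |z|=15,\\
Sq\,x_3=x_3+x_5+x_3^2,\quad Sq\,x_5=x_5+x_3^2+x_9,\\
Sq\,x_7=x_7+x_9,\quad Sq\,x_9=x_9,
\end{gather*}
and $x_6$ pulls back to $x_3^2$. The space $B$ is the circle bundle over $X$ with Euler class $x_2$, so $H^*(B)$ is exterior on $x_6$ and a class of degree $15$. By the Leray-Hirsch theorem, we may take this class for $z$.

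Since $P^{k-1}$ is a $k$-fold fibrewise join, classes $a_1,\dots,a_k\in\tilde H^*(G)$ have a product $[a_1|\cdots|a_k]\in H^*(G,P^{k-1})$. It is $H^*(G)$-multilinear and obeys the Cartan formula. As $x_3^4=0$, there is $y\in H^{11}(P^3)$ with $\delta y=[x_3|x_3|x_3|x_3]$.

\begin{lem}\label{l:sq4}
$Sq^4y=z$ on $P^1$.
\end{lem}

\begin{proof}
For a space $Z$, let $C_Z$ be the cone of the reduced diagonal $\bar\Delta:Z\to Z\wedge Z$. Choose $c\in H^{12}(C_X)$ restricting to $x_6\otimes x_6$. Then $Sq^4c$ restricts to $x_2^4\otimes x_2^4$. Since $H^*(B\wedge B)$ vanishes in degrees $15$ and $16$, we have $H^{16}(C_B)\cong H^{15}(B)$. For the same reason, $x_2^4\otimes x_2^4$ has a unique lift to $H^{16}(X\wedge X,B\wedge B)$. This lift is $\theta x_2^3\otimes x_2^4$, where $\theta\in H^2(X,B)$ is the Thom class.

If $Sq^4c$ vanished on $C_B$, this lift would be killed by $\bar\Delta^*$. But its image is $\theta x_2^7\ne0$. So on $C_B$, the class $Sq^4c$ corresponds to $z$.

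The map $(G,P^1)\to(G\times G,G\vee G)$ induces $\Sigma P^1\to C_G\to C_B$. It pulls $c$ back to a class $y'\in H^{11}(P^1)$ with $\delta y'=[x_3^2|x_3^2]$ and $Sq^4y'=z$. The difference between $y'$ and $y|_{P^1}$ comes from $H^{11}(G)$. That group consists of decomposables, which vanish on the suspension $P^1$.
\end{proof}

Since $P^8=P^3*_GP^4$, excision gives $H^*(P^8,P^4)\cong H^*(P^3,P^3\times_GP^4)$. We thus have a product
\[
H^*(P^3)\otimes_{H^*(G)}H^*(G,P^4)\longrightarrow H^*(P^8),
\]
a form of the partial product of \cite{IK}. It obeys the Cartan formula and extends the cup product of $G$.

Put $t=[x_3|x_5|x_3^2|x_7|x_9]$. In a bracket of five monomials with at least six factors in all, multilinearity lets us redistribute the factors freely among the five non-empty places. Such a bracket vanishes if it contains $x_5$ twice or $x_9$ twice. It also vanishes if it has eight factors, four of which are $x_3$. Expanding $Sq\,t$ with these rules gives
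\[
Sq\,t=t+Sq^1t,\qquad Sq^1t=x_3^2\,[x_3|x_3|x_3|x_7|x_9].
\]

The class $Sq^4y-z$ vanishes on $P^1$ by Lemma \ref{l:sq4}, and hence on $P^2$, since $P^2/P^1$ has only even cells. The class $Sq^3y$ has even degree, so it vanishes on $P^1$. Each $P^k$ is obtained from $P^{k-1}$ by attaching a cone. Therefore $x_3(Sq^4y-z)=0$ and $x_3^2Sq^3y=0$ on $P^3$. As $t$ is divisible by $x_3$, we obtain
\[
Sq^4(y\cdot t)=Sq^4y\cdot t+Sq^3y\cdot Sq^1t=e_8^*(x_3^3x_5x_7x_9z).
\]
A left inverse of $e_8^*$ commuting with $Sq^4$ would put the top class of $G$ in $Sq^4H^{41}(G)=0$. Hence $\Mwgt(G;\F)\ge9$, and Theorem \ref{t:10} is proved.

\section{Proof of Theorem \ref{t:11}}\label{s:11}

Let $G=\Spin(11)$. The top class $x_3^3x_5^3x_7x_9z$ of $H^*(G;\F)$ gives $\cat(G)\ge9$ (see \cite{IKT}). By Proposition \ref{p:key}, it remains to lift $[B]$ to $\pi_{31,5}Q$.

The space $B$ is a circle bundle over the complex manifold $X=\SO(11)/\Un(5)$. By \cite{MT}, $H^*(X;\Z)$ is generated by classes $a_i$ of degree $2i$, with $a_i=0$ for $i>5$, subject to
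\[
a_i^2-2a_{i-1}a_{i+1}+2a_{i-2}a_{i+2}-\cdots+(-1)^ia_{2i}=0 .
\]
The Euler class is $\pm a_1$, since $B$ is $2$-connected. The Gysin sequence gives
\[
H^{\mathrm{ev}}(B;\Z)=\Z[a_3,a_5]/(a_3^2,\,2a_3a_5,\,a_5^2).
\]
By duality, $H^{\mathrm{odd}}(B;\Z)$ is free on generators of degrees $21$, $25$ and $31$. Choose lifts $\alpha\in BP^6(B)$ and $\beta\in BP^{10}(B)$ of $a_3$ and $a_5$, pulled back from $X$.

\begin{lem}\label{l:squares}
$\alpha^2=2\alpha\beta=\beta^2=0$ in $BP^*(B)$.
\end{lem}

\begin{proof}
The Atiyah-Hirzebruch spectral sequence gives the last two relations, and shows that $\alpha^2$ is $0$ or $v_1^2\alpha\beta$. Map to $2$-local $K$-theory by the ring map sending $v_1$ to a unit. There $\alpha\beta\ne0$, because $B$ has no odd cohomology below degree $16$. So it suffices to show $\alpha^2=0$ in $K^0(B)$.

Let $V=G\times_H\C^5$. Representations of $G$ give trivial bundles on $B$. The vector representation, the spin representation and the second exterior power of the vector representation give in turn
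\[
V+V^*=10,\qquad\Lambda^2V+\Lambda^2V^*=20,\qquad V\otimes V^*=25.
\]
Hence $(V-5)^2=0$. Since $\pi_5(G)=0$, the map $\pi_6(B)\to\pi_5(H)$ is onto, so $V-5$ restricts to a generator on the bottom cell $S^6$. Thus $V-5$ is a unit multiple of $\alpha$ modulo $\beta$ and $\alpha\beta$. Its square is then a unit multiple of $\alpha^2$.
\end{proof}

Consider the $BP$-homology spectral sequence of $Y^{\mathfrak h}_\bullet$, whose $E^2$-term is $E$. Since $B$ is stably complex, the Thom isomorphism identifies it with that of $Y_\bullet$, by the identity on $E^2$. The differentials of even length vanish by parity.

\begin{lem}\label{l:phi}
We have $E^4=E^\infty$, and $E^\infty_w=0$ for $w>5$. The module $E^\infty_5$ is generated by the class of a $d^3$-cycle $\varphi\in E_5$ of dimension $31$ which is primitive for the $BP_*BP$-coaction.
\end{lem}

\begin{proof}
We use the dual, multiplicative spectral sequence for $BP^*(B)$. The classes $\alpha$ and $\beta$ have filtration at least $2$, by parity. Reduction to ordinary cohomology shows that their leading terms, denoted by the same letters, can serve as the polynomial generators in Lemma \ref{l:E}. Their span $N\subset E_2^2$ consists of all leading terms of elements of $\widetilde{BP}{}^{\mathrm{ev}}(B)$, so it is a subcomodule. With $L=E_2^1$, we have $E_3=\Sym(N)\otimes\Lambda(L)$ as a comodule algebra.

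By Lemma \ref{l:squares}, there are $y_{11},y_{15},y_{19}\in L$ with
\[
d_3y_{11}=\alpha^2,\qquad d_3y_{15}=2\alpha\beta,\qquad d_3y_{19}=\beta^2.
\]
They form a basis of $L$. Indeed, after reduction to $\Z_{(2)}$-cohomology, $\alpha^2$ and $\beta^2$ are not divisible by $2$, and $\alpha\beta$ is not a boundary because $a_3a_5\ne0$. So $E_3$ is the Koszul complex on these three quadrics.

Since $\alpha^2,\beta^2$ is a regular sequence, the cohomology of this complex consists of the cokernel of $2\alpha\beta$ on $BP^*[\alpha,\beta]/(\alpha^2,\beta^2)$, together with $y_{15}$ times its kernel. It lies in filtrations at most $5$, and in filtration $5$ it is free on
\[
g=y_{15}\alpha\beta-2y_{11}\beta^2 .
\]
Dually, $E^4_w=0$ for $w>5$, and $E^4_5$ is free on a class dual to $g$. As filtration $0$ splits off, there are no further differentials.

The map $d_3$ identifies $L$, up to a shift, with the subcomodule of $\Sym^2N$ spanned by the squares. Define
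\[
\varphi:L\otimes\Sym^2N\longrightarrow(\Lambda^2N)^{\otimes2}\cong BP^*,\qquad
\varphi(a^2\otimes bc)=(a\wedge b)\otimes(a\wedge c),
\]
and extend it by zero on the other summand $\Lambda^3L\otimes N$ of $E_2^5$. This map is natural in $N$, so it is a comodule map. In other words, $\varphi$ is a primitive element of $E_5$, of dimension $31$. It is symmetric on $L\otimes L$, so it kills $d_3(\Lambda^2L)$ and is a $d^3$-cycle. Finally, $\varphi(g)=-1-2=-3$ is a unit.
\end{proof}

Put $M_w=\pi_{*,w}(\nu BP\otimes Q)$, where we keep only the dimensions congruent to $w$ modulo $2$. By fact (3) of Section \ref{s:transfer}, $\nu BP\otimes Q$ is obtained by realizing the levelwise Whitehead towers of $BP\wedge Y^{\mathfrak h}_\bullet$. Its $\tau$-Bockstein spectral sequence is therefore the one above. By Lemma \ref{l:phi}, we have exact sequences of comodules
\begin{equation}\label{eq:rees}
0\to D_w\to M_w\to BP_*(\tau^{-1}Q),\qquad D_w=d^3E_{w+3}.
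\end{equation}
For $w\ge5$, the last map is onto in the dimensions considered. The reduction $M_w\to E_w$ modulo $\tau$ restricts to the inclusion of $D_w$.

Lift the Hurewicz image of $[B]$ to $y\in M_5$. After changing $y$ by an element of $D_5$, we may assume that its reduction is a $\Z_{(2)}$-multiple of $\varphi$. The comodule map $M_5\to E_5\oplus BP_*(\tau^{-1}Q)$ is injective, and both components of the image of $y$ are primitive. Hence $y$ is primitive.

Let $Z$ be the fibre of $Q\to\tau^{-1}Q$ in synthetic spectra. The obstruction to the required lift is the boundary $\partial[B]\in\pi_{30,4}Z$. We examine it in the $\nu BP$-based Adams spectral sequence. This converges, since $Z$ is bounded below in dimension and the fibre of $S^{0,0}\to\nu BP$ has cells only in positive dimensions.

The primitive $y$ extends to the first partial totalization $\mathrm{Tot}_1$ of the Adams resolution of $Q$. By the surjectivity in (\ref{eq:rees}) for $w=6$, the extension can be chosen to map to the class determined by $[B]$. Thus $\partial[B]$ has Adams filtration at least $2$.

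By (\ref{eq:rees}), the $E_2$-term in filtration $s$ for $\pi_{30,4}Z$ is $\Ext^{s,30+s}(D_{4+s})$. For $s\ge2$, Lemma \ref{l:E} shows that $D_{4+s}=d^3E_{7+s}$ vanishes below dimension $34$, except that $D_7$ begins in dimension $29$. For a comodule beginning in dimension $c$, we have $\Ext^{s,t}=0$ when $t<c+2s$. So all these groups vanish, and $\partial[B]=0$. This proves Theorem \ref{t:11}.

\section{Proof of Theorem \ref{t:sp}}

We use a consequence of the nilpotence theorem due to Hopkins and Smith (see \cite{Ma} and \cite[Appendix B]{BHS}). For each prime $p$ there is a function $f_p(t)=o(t)$ such that, for every connective $p$-local spectrum $X$, each element of $\pi_tX$ of Adams-Novikov filtration at least $f_p(t)$ is zero. An element of filtration greater than $t/(2p-3)$ is also zero, because the fibre of $S_{(p)}\to BP$ begins in dimension $2p-3$. Hence, for given $\epsilon>0$ and all large $t$, filtration at least $\epsilon t/2$ forces vanishing at all primes at once.

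Let $G=\Symp(n)$ and $d=2n^2+n$. The ring $H_*(\Omega G;\Z)$ is commutative, and the fibrations $\Omega\Symp(k-1)\to\Omega\Symp(k)\to\Omega S^{4k-1}$ show that it is polynomial on $n$ generators. Fix $r\ge1$, and put $\epsilon=2^{-r}$ and $m=\lceil\epsilon d\rceil$. For large $n$ we have $m-n\ge\epsilon d/2$. So $o_m=0$ by Lemma \ref{l:filt}, and $\rcat(G)\le m$. Since $2^rm\ge d$, Theorem \ref{t:stable} gives $\cat(G)<r(m+1)$. Therefore
\[
\limsup_{n\to\infty}\frac{\cat(\Symp(n))}{2n^2+n}\le\frac r{2^r}.
\]
Letting $r\to\infty$ proves Theorem \ref{t:sp}.

\section{Proof of Theorem \ref{t:so}}

Astey \cite{As} and Davis \cite{Da} used $BP$-Euler classes on a product of two real projective spaces to obstruct sections and immersions. We use about $\log_2n$ factors, and a cohomology theory whose height is the number of factors. Let $s(j)$ be the sum of the binary digits of $j$.

\begin{prop}\label{p:so}
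Let $h\ge2$, let $M$ be a positive multiple of $2^k$, and put $f=hs(M)-s(hM)$ and $u=2^{h-1}f$. If $(h-1)u<2^k$ and $n\ge2(M+u+1)$, then
\[
\cat(\SO(n))\ge2(hM-f).
\]
\end{prop}

Let $E$ now denote Morava $E$-theory of height $h$ over $\F$, a commutative ring spectrum by \cite{GH}. We have $E^0=\Z_2[[u_1,\dots,u_{h-1}]]$. The formal group law $F$ is induced from $BP$ by $v_i\mapsto u_i$ for $i<h$, $v_h\mapsto1$ and $v_i\mapsto0$ for $i>h$.

Let $R$ be Drinfeld's ring of level $2$ structures on $F$ (see \cite[Proposition 4.3]{Dr} and \cite{St1}). It is a quotient of $E^0[[x_1,\dots,x_h]]$, and it is a regular local ring of dimension $h$ with maximal ideal $\m=(x_1,\dots,x_h)$. In $R[[t]]$ we have
\begin{equation}\label{eq:level}
[2](t)=\text{(unit)}\cdot\prod_{I\subset\{1,\dots,h\}}(t-x_I),
\end{equation}
where $x_I$ is the formal sum of the $x_i$ with $i\in I$. Put $y=x_1+_F\cdots+_Fx_h$.

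\begin{lem}\label{l:ideal}
If $4\le2l\le n$ and $\cat(\SO(n))<2N$, then $y^N\in(x_1^l,\dots,x_h^l)R$.
\end{lem}

\begin{proof}
Let $\xi$ be the real line bundle of $\Spin(n)\to\SO(n)$. It is trivial on each of $2N$ open sets covering $\SO(n)$, so $2N\xi=N(\xi\otimes\C)$ has a nowhere vanishing section. Put $X=(\mathbb RP^{2l-1})^h$. The product of $h$ copies of the reflection map $\mathbb RP^{2l-1}\to\SO(n)$ pulls $\xi$ back to the tensor product of the tautological bundles $\xi_i$. Hence $y^N=0$ in $E^0(X)$, where $x_i$ is the Euler class of $\xi_i\otimes\C$.

Let $A$ be the spectrum of $E$-cochains on $(\C P^\infty)^h$, so that $\pi_0A=E^0[[x_1,\dots,x_h]]$. If $L_i$ are the tautological line bundles, then $X$ is equivalent to the fibre product of the sphere bundles of all $lL_i$ and $L_i^{\otimes2}$. The $E$-cochains on $X$ are therefore the smash product over $A$ of the cofibres $A/x_i^l$ and $A/[2](x_i)$.

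Since $\pi_0A$ and $R$ are regular, the kernel $J$ of $\pi_0A\to R/(x_1^l,\dots,x_h^l)$ is generated by a regular sequence. Each cofibre $A/g$ with $g\ne0$ has a unital product \cite{St2}. Hence there is an $A$-module $A/J$ with a unital product and $\pi_0(A/J)=\pi_0A/J$. Its unit extends over each $A/x_i^l$ and $A/[2](x_i)$. Multiplying these extensions gives a $\pi_0A$-linear map $E^0(X)\to\pi_0A/J$ which preserves $1$. Thus $y^N\in J$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:so}]
Put $q=2^h-1$. The graded ring associated with $\m$ is $\F[x_1,\dots,x_h]$. By (\ref{eq:level}), $2$ lies in $\m^q$, and its initial form is the product $\Delta$ of all non-zero linear forms. The degree of $\Delta$ in each variable is $2^{h-1}$.

The coefficient of $t^{2^i}$ in $[2](t)$ is congruent to $u_i$ modulo $(2,u_1,\dots,u_{i-1})$. So (\ref{eq:level}) and induction give $u_i\in\m^{2^h-2^i}$. In the formal group law of $BP$, every term of total degree $j\ge2$ involves some $v_i$ with $2^i\le j$. Therefore
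\begin{equation}\label{eq:add}
y\equiv\ell=x_1+\cdots+x_h\pmod{\m^{q+1}}.
\end{equation}

Put $N=hM$, $l=M+u+1$ and
\[
\mathfrak a=(x_1^l,\dots,x_h^l)+\m^{N+q(f+1)}.
\]
Suppose that the proposition fails. Then $y^{N-f}\in\mathfrak a$ by Lemma \ref{l:ideal}. In the expansion of $\ell^N=(y+(\ell-y))^N$, the term $y^{N-j}(\ell-y)^j$ is divisible by $y^{N-f}$ if $j\le f$, and lies in $\m^{N+qj}$ for every $j$ by (\ref{eq:add}). Hence $\ell^N\in\mathfrak a$.

On the other hand, expand $\ell^N$ in monomials. Modulo the $x_i^l$, only the monomials $\prod x_i^{M+d_i}$ with $\sum d_i=0$ and $d_i\le u$ remain. For these we have $|d_i|\le(h-1)u<2^k$. The coefficient of such a monomial has $2$-adic valuation $\sum s(M+d_i)-s(N)$. If $0<d<2^k$, then
\[
s(M+d)>s(M),\qquad s(M-d)=s(M-2^k)+s(2^k-d)\ge s(M).
\]
So the valuation is $f$ if all $d_i$ vanish, and exceeds $f$ otherwise. As $2\in\m^q$, we obtain
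\[
\ell^N\equiv\text{(unit)}\cdot2^f(x_1\cdots x_h)^M\pmod{\mathfrak a}.
\]
The right side has initial form $\Delta^f(x_1\cdots x_h)^M$, of total degree $N+qf$ and of degree $M+u<l$ in each variable. This form is non-zero in $\F[x_1,\dots,x_h]/(x_1^l,\dots,x_h^l)$, which is the graded ring associated with $R/(x_1^l,\dots,x_h^l)$. Hence $\ell^N\notin\mathfrak a$, a contradiction.
\end{proof}

For large $n$, put $L=\lfloor\log_2n\rfloor$ and $\lambda=\lceil\log_2L\rceil$, and take
\[
k=L-\lambda,\qquad h=L-4\lambda,\qquad M=2^k\bigl(\lfloor n/2^{k+1}\rfloor-1\bigr).
\]
Then $f\le L^2$ and $hu\le L^32^{h-1}<2^k$. Also $M+u+1\le M+2^k\le n/2$. Proposition \ref{p:so} gives
\[
\cat(\SO(n))\ge(L-4\lambda)(n-4n/L)-2L^2=n\log_2n-O(n\log\log n).
\]

For the explicit example, take $h=11$, $k=17$ and $M=2^{17}$. Then $f=8$, $u=2^{13}$ and $2(M+u+1)=278530$. We obtain
\[
\cat(\SO(278530))\ge22\cdot2^{17}-16>21\cdot2^{17}+1=\cupl(\SO(278530);\F).
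\]
This proves Theorem \ref{t:so}.

\end{document}
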